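\documentclass[12pt]{amsart}

\usepackage{latexsym,amssymb,amsmath,stmaryrd}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{cl}{Corollary}
\newtheorem{lm}{Lemma}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Rr}{\mathring{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hn}[1]{\llbracket #1\rrbracket}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\BigO}{O}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}

\title[Steady solitons with unbounded curvature]
{Noncollapsed steady solitons with linear Ricci decay and unbounded curvature}
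\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C25, 53E20}
\keywords{steady Ricci soliton, curvature estimate, Eguchi--Hanson metric, gluing}

\begin{document}

\begin{abstract}
In every dimension $n\geq8$, we construct complete $\kappa$-noncollapsed gradient steady Ricci solitons with proper potential function whose Ricci curvature decays like $r^{-1}$ and whose Riemann curvature grows like $r^{\nu}$. The exponent $\nu$ can be arbitrarily large in each fixed dimension. Hence the bounded curvature conjecture fails for noncollapsed steady solitons with decaying Ricci curvature. The examples also show that the polynomial curvature estimate of Chan and Hsiao is optimal, and that $\mathcal{L}^{1}$ is the sharp integrability in Hsiao's curvature bound. They are obtained by resolving an orbifold soliton with Eguchi--Hanson metrics whose size tends to zero at infinity.
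\end{abstract}

\maketitle

\section{Introduction}

A \textit{gradient steady Ricci soliton} is a Riemannian manifold $(\M^{n},g)$ together with a smooth function $f$ such that
\begin{equation}
\Ric+\Hess f=0.
\end{equation}
Such metrics move by diffeomorphisms under the Ricci flow, and they are the standard models for Type II singularities \cite{H95}. On a complete steady soliton, $\scal+|\nabla f|^{2}$ is constant \cite{H95} and $\scal\geq0$ \cite{C09}, so the scalar curvature is always bounded. According to a folklore conjecture, recorded in \cite{Hs26}, the full curvature tensor should be bounded as well.

\vskip0.2cm
Some hypothesis is needed to exclude degenerate counterexamples. The Gibbons--Hawking metrics with infinitely many centers \cite{AKL89} include Ricci flat manifolds of unbounded curvature, and one may take their product with any steady soliton. These products are ruled out by the following standard assumption.
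\begin{itemize}
\item[\textbf{(A0)}] $(\M^{n},g,f)$ is complete and not Ricci flat, $f$ is proper and negative, and $\scal+|\nabla f|^{2}=1$.
\end{itemize}
For the study of singularities, one also asks that the soliton be \textit{$\kappa$-noncollapsed}. We use this term in the strong sense: for some $\kappa>0$ and all $R>0$, we have $\vol B_{g}(x,R)\geq\kappa R^{n}$ whenever $\scal\leq R^{-2}$ on $B_{g}(x,R)$. We write $r$ for the distance to a fixed point.

\vskip0.2cm
There are many positive results. In dimension four, the curvature of a non-Ricci flat steady soliton is bounded if $\scal\rightarrow0$ at infinity \cite{CC20,C19}, and also if the soliton is a singularity model \cite{CFSZ20}. In higher dimensions, the curvature is bounded if the Ricci curvature is bounded and the injectivity radius is bounded below \cite{C20}, or if the harmonic radius is bounded below \cite[Corollary 1]{Hs26}. Under \textbf{(A0)}, Chan and Hsiao \cite[Theorem 2]{CH25} proved that
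\begin{equation}\label{eq-CH}
|{\Ric}|=\BigO(r^{-1})\quad\Longrightarrow\quad|{\Rm}|=\BigO(r^{N})\ \text{ for some }N.
\end{equation}
They asked for the optimal bound on $|{\Rm}|$ under conditions on $\Ric$ and $f$ alone, and they obtained boundedness when $|{\Ric}|=\BigO(r^{-1-\epsilon})$. Hsiao \cite[Theorem 2]{Hs26} weakened this to $|{\Ric}|=\BigO(h(r))$ with $h\in\mathcal{L}^{1}$ non-increasing. These results leave open the rate $r^{-1}$, which is the rate of the Bryant soliton.

\vskip0.2cm
Our main result shows that at this rate the conjecture is false and \eqref{eq-CH} is the best possible conclusion, even for noncollapsed solitons.

\begin{thm}\label{thm-main}
Let $n\geq8$ and $N>0$. Then there exist $\nu>N$, $C>1$ and a gradient steady Ricci soliton $(\M^{n},g,f)$ satisfying \textbf{(A0)} such that
\begin{enumerate}
\item $|{\Ric}|\leq C(1+r)^{-1}$ on $\M$, and $r\cdot\scal\rightarrow\frac{n-1}{2}$ as $r\rightarrow\infty$;
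\item $(\M,g)$ is $\kappa$-noncollapsed;
\item $C^{-1}R^{\nu}\leq\max_{\{r=R\}}|{\Rm}|\leq CR^{\nu}$ for all $R\gg1$.
\end{enumerate}
\end{thm}

\begin{cl}\label{cl-sharp}
Let $n\geq8$. The following hold already among $\kappa$-noncollapsed steady solitons satisfying \textbf{(A0)}.
\begin{enumerate}
\item The exponent $N$ in \eqref{eq-CH} cannot be chosen to depend only on $n$.
\item The curvature bound of \cite[Theorem 2]{Hs26} fails if $h\in\mathcal{L}^{1}$ is weakened to $h\in\bigcap_{p>1}\mathcal{L}^{p}$.
\item A two-sided Ricci bound and a positive lower bound for the volumes of unit balls do not imply that $\Rm$ is bounded.
\end{enumerate}
\end{cl}

We deduce Theorem \ref{thm-main} from a gluing theorem whose input is the following. Our conventions are that $R_{ijij}$ is the sectional curvature and that $(\Rr h)_{ij}:=R_{ikjl}h_{kl}$ for symmetric $2$-tensors $h$.

\begin{df}\label{df-admissible}
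Let $\nu>0$. A closed connected Einstein manifold $(Y^{5},g_{Y})$ with $\Ric=4g_{Y}$ is \textit{$\nu$-admissible} if there are a compact group $G$ of isometries with identity component $T^{3}$ and a central involution $\iota\in G$ with the following properties.
\begin{itemize}
\item[\textbf{(E1)}] The fixed set $\Gamma$ of $\iota$ is a nonempty finite union of circles, and $G$ is transitive on $\Gamma$.
\item[\textbf{(E2)}] The normal bundle of $\Gamma$ has a $G$-invariant orthogonal complex structure $J$ such that orthonormal normal frames $e_{1},e_{2}=Je_{1},e_{3},e_{4}=Je_{3}$ have isotropic curvature
\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}=-8\nu.
\]
\item[\textbf{(E3)}] $\Rr\leq4(1+\nu)$ on $Y$.
\end{itemize}
We then denote by $\N^{5}$ the closed manifold obtained from $Y/\iota$ by replacing each normal cone $\mathbb{C}^{2}/\{\pm1\}$ along $\Gamma$ by its minimal resolution with respect to $J$.
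\end{df}

\begin{thm}\label{thm-gluing}
Let $Y$ be $\nu$-admissible, let $m\geq2$, and put $n=m+6$. Then $\M^{n}=\R^{m+1}\times\N$ carries a gradient steady Ricci soliton which satisfies \textbf{(A0)} and properties (1)--(3) of Theorem \ref{thm-main} with exponent $\nu$.
\end{thm}

We will show that the Sasaki--Einstein manifolds $Y^{p,q}$ of \cite{GMSW04} with $p,q$ odd are admissible, with $\nu\rightarrow\infty$ as $q/p\rightarrow1$. For instance, $Y^{7,3}$ gives $\nu=13/6$.

\begin{rmk}
We do not claim that these solitons are blow-up limits of Ricci flows on closed manifolds. The construction also does not cover $n=5,6,7$. In dimension four, properties (1) and (3) are incompatible by \cite{C19}.
\end{rmk}

We now describe the construction and its sources. We start from a doubly warped soliton of Ivey \cite{I94} on $\R^{m+1}\times Y$, divide by $\iota$, and insert Eguchi--Hanson metrics of variable size $\eps$ along the singular set. The soliton equation forces $\eps^{2}$ to approximately solve a linear equation on the singular set, and the potential in this equation is the isotropic curvature in \textbf{(E2)}. Since it is negative, we get $\eps^{2}\asymp r^{-\nu}$. The curvature is then of order $\eps^{-2}$, whereas the Ricci curvature sees only $|\nabla\log\eps|=\BigO(r^{-1})$.

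\vskip0.2cm
The effect of the orbifold curvature on an Eguchi--Hanson bubble was discovered by Biquard \cite{Bi13}. Brendle and Kapouleas \cite{BK17}, and then Deruelle and Ozuch \cite{DO24}, turned gluing obstructions into laws for the size of a bubble along ancient Ricci flows on closed four-manifolds. The flow in \cite{BK17} has unbounded curvature as $t\rightarrow-\infty$. Our equation for $\eps$ is an elliptic counterpart, along a noncompact singular set, of the law in \cite{DO24}. Families of Eguchi--Hanson metrics were glued along compact singular sets in \cite{JK21}.

\vskip0.2cm
The paper is organized as follows. Section \ref{sec-prelim} contains the gauge fixing and the two building blocks. In Section \ref{sec-resolution} we resolve $Y/\iota$ and compute the obstruction. In Section \ref{sec-approx} we construct approximate solitons and invert the linearized operator. Theorems \ref{thm-gluing} and \ref{thm-main} are proved in Sections \ref{sec-gluing} and \ref{sec-main}.

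\section{Preliminaries}\label{sec-prelim}

We write $\Delta_{f}=\Delta-\nabla_{\nabla f}$ and $L=\Delta+2\Rr$, and we identify symmetric $2$-tensors with endomorphisms. The notation $A\asymp B$ means $C^{-1}B\leq A\leq CB$. Until Section \ref{sec-main} we fix $m\geq2$ and a $\nu$-admissible $Y$, and we put
\[
\mu:=4(1+\nu).
\]

\subsection{Gauge fixing}
For a pair $(g,f)$, set
\[
E(g,f):=\Ric+\Hess f,\qquad S(g,f):=\Delta_{f}f+1.
\]
Then $E=S=0$ exactly when $(g,f)$ is a steady soliton with $\scal+|\nabla f|^{2}=1$. For any pair, the contracted Bianchi identity gives
\begin{equation}\label{eq-bianchi}
\dv E-E(\nabla f,\cdot)-\tfrac12d\tr E-\tfrac12dS=0.
\end{equation}
Fix a background pair $(\bar g,\bar f)$, and write $\bar E=E(\bar g,\bar f)$ and $\bar S=S(\bar g,\bar f)$. For $g=\bar g+h$ and $f=\bar f+\varphi$, define
\begin{gather*}
\xi:=\dv_{\bar g}h-h(\nabla^{\bar g}\bar f,\cdot)-\tfrac12d\tr_{\bar g}h+d\varphi,\\
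\mathcal{E}:=E(g,f)-\sym\nabla^{g}\xi,\qquad\mathcal{S}:=S(g,f)+\xi(\nabla^{g}f).
\end{gather*}
The variation formulas for $\Ric$ and $\Hess$ give
\begin{equation}\label{eq-expansion}
\begin{aligned}
\mathcal{E}&=\bar E-\tfrac12\mathcal{L}h+Q_{1}(h,\varphi),\qquad\mathcal{L}:=\Delta_{\bar f}+2\Rr_{\bar g},\\
\mathcal{S}&=\bar S+\Delta_{\bar f}\varphi-\langle h,\Hess\bar f\rangle+Q_{2}(h,\varphi).
\end{aligned}
\end{equation}
Here the operators are those of $\bar g$, and both $Q_{1}-\frac12(\bar E\circ h+h\circ\bar E)$ and $Q_{2}$ vanish to second order at $(h,\varphi)=0$. The next lemma uses the maximum principle argument of \cite{FLW11}.

\begin{lm}\label{lm-gauge}
Suppose that $\bar g,\bar f,h,\varphi$ are locally $\mathcal{C}^{2,1/2}$ on a connected noncompact manifold, that $\mathcal{E}=\mathcal{S}=0$, and that $|\xi|_{g}\rightarrow0$ at infinity. Then $E(g,f)=S(g,f)=0$, and $(g,f)$ is smooth in harmonic coordinates.
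\end{lm}

\begin{proof}[Proof of Lemma \ref{lm-gauge}]
By approximation, \eqref{eq-bianchi} holds weakly for $\mathcal{C}^{2}$ pairs. Substituting $E=\sym\nabla\xi$ and $S=-\xi(\nabla f)$ into it yields $\Delta_{f}\xi+E(\xi,\cdot)=0$. Thus $\xi\in\mathcal{C}^{2}$ and
\[
\Delta_{f}|\xi|^{2}+\langle\xi,\nabla|\xi|^{2}\rangle=2|\nabla\xi|^{2}\geq0.
\]
The maximum principle gives $\xi=0$. Smoothness follows by bootstrapping the equations $\Delta f=|\nabla f|^{2}-1$ and $\Ric=-\Hess f$ in harmonic coordinates.
\end{proof}

\subsection{Doubly warped solitons}
On $B\times Y$, where $B=\R^{m+1}$, consider
\[
g_{0}=g_{B}+b(s)^{2}g_{Y},\qquad g_{B}=ds^{2}+a(s)^{2}g_{S^{m}},\qquad f_{0}=-F(s).
\]
Put $u_{1}=a'/a$, $u_{2}=b'/b$, $\mathcal{A}=a^{m}b^{5}e^{F}$ and $H=\mathcal{A}'/\mathcal{A}$. On radial functions, the drift Laplacian of $(g_{0},f_{0})$ is $\Delta_{0}=\partial_{s}^{2}+H\partial_{s}$. The equations $E=S=0$ read
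\begin{equation}\label{eq-ode}
\begin{gathered}
u_{1}'+Hu_{1}=(m-1)a^{-2},\qquad u_{2}'+Hu_{2}=4b^{-2},\\
H'=-mu_{1}^{2}-5u_{2}^{2},\qquad F''+HF'=1.
\end{gathered}
\end{equation}
For every $b_{0}\geq1$ there is a solution near $s=0$, with $b(0)=b_{0}$ and $F(0)=0$, for which $(g_{0},f_{0})$ is smooth \cite{I94,Bu11}.

In the unknowns $U=(b/b_{0}-1,u_{2},F',H-m/s)$, this solution satisfies a system
\[
U'+s^{-1}\mathbb{A}U=\Phi(U,b_{0}^{-2}),\qquad U(0)=0,
\]
where $\Phi$ is smooth and $\mathbb{A}$ is a constant triangular matrix with diagonal $(0,m,m,2)$. The equivalent integral equation $U(s)=\int_{0}^{s}(t/s)^{\mathbb{A}}\Phi\,dt$ shows that $U$, $U'$ and $U/s$ depend continuously on $b_{0}^{-2}\in[0,1]$, locally uniformly in $s$. The parameter value $0$ gives the Bryant soliton on $B$, which has positive sectional curvature \cite[Chapter 1]{C+07}.

\vskip0.2cm
We will use the following elementary fact repeatedly.
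\begin{itemize}
\item[$(*)$] Let $\phi'+c\phi=d$ on $[1,\infty)$, with $\liminf c>0$, and let $k\geq0$. If $d=\BigO(s^{-k})$, then $\phi=\BigO(s^{-k})$. If $c\rightarrow1$ and $s^{k}d\rightarrow d_{\infty}$, then $s^{k}\phi\rightarrow d_{\infty}$.
\end{itemize}
The next lemma is essentially contained in \cite{I94,DW09}.

\begin{lm}\label{lm-warped}
The solution exists for all $s\geq0$. The function $b$ increases, $H$ decreases to $1$, and as $s\rightarrow\infty$,
\[
\frac{a^{2}}{s}\rightarrow2(m-1),\quad\frac{b^{2}}{s}\rightarrow8,\quad su_{i}\rightarrow\frac12,\quad su_{i}'\rightarrow0,\quad F'\rightarrow1,\quad sF''\rightarrow0.
\]
Moreover $\scal_{g_{0}}\asymp b^{-2}$, $s\cdot\scal_{g_{0}}\rightarrow\frac{m+5}{2}$, and on $B$, for every $j\geq1$,
\[
|\nabla^{j}\log b|+|\nabla^{j+1}F|+|\nabla^{j-1}\Rm_{g_{B}}|\leq C_{j}b^{-2}.
\]
\end{lm}

\begin{proof}[Proof of Lemma \ref{lm-warped}]
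By \eqref{eq-ode}, $(\mathcal{A}u_{i})'>0$, so $u_{i}>0$. The four equations combine to
\begin{equation}\label{eq-constraint}
H^{2}=1+mu_{1}^{2}+5u_{2}^{2}+m(m-1)a^{-2}+20b^{-2}.
\end{equation}
Thus $H>1$. Since $H$ decreases, $u_{i}$ and $u_{i}'$ are bounded away from $s=0$, and the solution is global. The equation for $H'$ gives $u_{i}\in\mathcal{L}^{2}([1,\infty))$, hence $u_{i}\rightarrow0$. If $a$ or $b$ had a finite limit, then $u_{1}'$ or $u_{2}'$ would have a positive limit. So $a,b\rightarrow\infty$ and $H\rightarrow1$. Applying $(*)$ to
\[
(aa')'+(H-2u_{1})aa'=m-1,\qquad(bb')'+(H-2u_{2})bb'=4
\]
gives $aa'\rightarrow m-1$ and $bb'\rightarrow4$. The other limits and the derivative bounds follow from \eqref{eq-ode} and its derivatives, using $F'=H-mu_{1}-5u_{2}$. Finally, $\scal_{g_{0}}=F''+(mu_{1}+5u_{2})F'$, and this is positive by \cite{C09} and the strong maximum principle.
\end{proof}

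The same proof applies to the Bryant soliton, with the terms involving $b$ deleted. Let $k_{B}$ be the largest eigenvalue of $\Rr_{g_{B}}$. By \textbf{(E3)} and the curvature formulas for warped products, there is $C_{0}=C_{0}(m)$ such that
\begin{equation}\label{eq-V}
2\Rr_{g_{0}}\leq V:=2\max\{k_{B},\mu b^{-2}\}+C_{0}\left(b^{-1}|\nabla^{2}b|+b^{-2}|\nabla b|^{2}\right).
\end{equation}
The function $V$ is positive, continuous and radial. By Lemma \ref{lm-warped}, $sV\rightarrow1+\nu$.

\begin{lm}\label{lm-radial}
If $b_{0}$ is sufficiently large, then the following hold.
\begin{enumerate}
\item There is a smooth radial function $z\asymp b^{-2-2\nu}$ on $B$ with
\[
\Delta_{0}z=-2\mu b^{-2}z,\qquad|\nabla^{j}\log z|\leq C_{j}b^{-2}\quad(j\geq1).
\]
\item For each $\beta>1+\nu$, there is a radial $\mathcal{C}^{2}$ function $\psi_{\beta}\asymp b^{-2\beta}$ with
\[
\Delta_{0}\psi_{\beta}+V\psi_{\beta}=-b^{-2\beta-2},\qquad|\nabla\log\psi_{\beta}|\leq Cb^{-2}.
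\]
\end{enumerate}
\end{lm}

\begin{proof}[Proof of Lemma \ref{lm-radial}]
Let $W\geq0$ be continuous and radial, with $sW\rightarrow c$. Let $\phi$ be the regular radial solution of $\Delta_{0}\phi+W\phi=0$ with $\phi(0)=1$. As long as $\phi>0$, the function $u=\phi'/\phi$ is nonpositive and satisfies
\begin{equation}\label{eq-riccati}
u'+(H+u)u=-W.
\end{equation}
Suppose that for some $s_{1}\geq0$,
\begin{equation}\label{eq-trap}
\phi>0\text{ on }[0,s_{1}],\qquad u(s_{1})>-\tfrac12,\qquad W<\tfrac14\text{ on }[s_{1},\infty).
\end{equation}
Since $H>1$, we would have $u'>0$ at any $s\geq s_{1}$ where $u=-\frac12$. Hence $u>-\frac12$ on $[s_{1},\infty)$. It follows that $\phi>0$ on $B$, and $(*)$ gives $su\rightarrow-c$.

\vskip0.2cm
For (1), take $W=2\mu b^{-2}$, $s_{1}=0$ and $b_{0}^{2}>8\mu$, and set $z=\phi$. The derivative bounds follow from \eqref{eq-riccati}. Since $\Delta_{0}\log(zb^{\mu/2})=-u^{2}=\BigO(s^{-2})$, fact $(*)$ shows that $\log(zb^{\mu/2})$ is bounded.

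\vskip0.2cm
For (2), take $W=V$. We first verify \eqref{eq-trap} on the Bryant soliton, where $V=2k_{B}$. As in \cite{AC05}, we use the scalar curvature as a supersolution. Let $K_{1},K_{2}>0$ be the radial and spherical sectional curvatures. On the span of $ds^{2}$ and $g_{B}$, the operator $\Rr$ has determinant $-mK_{1}^{2}<0$. On the orthogonal complement, its eigenvalues are $-K_{1}$ and $-K_{2}$. So $k_{B}$ is its only positive eigenvalue, and $\Rr(\Rr-k_{B})\geq0$. Testing with $g_{B}$ gives $|{\Ric}|^{2}\geq k_{B}\scal$. Therefore
\[
\Delta_{0}\scal=-2|{\Ric}|^{2}\leq-V\scal.
\]
It follows that $\mathcal{A}(\phi'\scal-\phi\scal')$ is non-decreasing while $\phi>0$. Hence $\phi>0$ everywhere and
\[
u\geq\frac{\scal'}{\scal}=-\frac{2F'F''}{\scal}\longrightarrow0.
\]
Next, \eqref{eq-ode} and \eqref{eq-constraint} give $V\leq C(m,\mu)\sqrt{H^{2}-1}$ wherever $H\leq2$, for all $b_{0}$. Choose $s_{1}$ so that on the Bryant soliton $u(s_{1})>-\frac12$, $H(s_{1})<2$ and $C(m,\mu)\sqrt{H(s_{1})^{2}-1}<\frac14$. By continuous dependence on $[0,s_{1}]$ and the monotonicity of $H$, condition \eqref{eq-trap} holds for all large $b_{0}$. For such $b_{0}$ we have $\phi>0$ and $su\rightarrow-(1+\nu)$. Define
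\[
\eta:=\frac{1}{\phi\mathcal{A}}\int_{0}^{s}\phi\mathcal{A}\,b^{-2\beta-2},\qquad\psi_{\beta}:=\phi\int_{s}^{\infty}\frac{\eta}{\phi}.
\]
Then $\eta'+(H+u)\eta=b^{-2\beta-2}$, so $\eta b^{2\beta+2}\rightarrow1$ by $(*)$. The second integral converges because $\beta>1+\nu$, and l'H\^opital's rule gives $\psi_{\beta}\asymp b^{-2\beta}$. The remaining assertions follow from $\psi_{\beta}'=u\psi_{\beta}-\eta$.
\end{proof}

We fix such a $b_{0}$ from now on. Constants may depend on it.

\subsection{The Eguchi--Hanson metric}
Let $X$ be the minimal resolution of $\mathbb{C}^{2}/\{\pm1\}$. For $x\in\mathbb{C}^{2}$ and $\delta>0$, put $t=|x|$ and $\rho=(t^{4}+\delta^{4})^{1/4}$. The Eguchi--Hanson metric of size $\delta$ is
\[
e_{\delta}=\frac{t^{2}}{\rho^{2}}\left(dt^{2}+t^{2}\alpha_{1}^{2}\right)+\rho^{2}\left(\alpha_{2}^{2}+\alpha_{3}^{2}\right),
\]
where $(\alpha_{i})$ is the standard coframe of $S^{3}$, with $\alpha_{1}$ dual to the Hopf field $Jx$. These metrics form a smooth family of $U(2)$-invariant hyperk\"ahler metrics on $X$ with a common volume form. Dilation identifies $e_{\delta}$ with $\delta^{2}e_{1}$. Let $\operatorname{pr}$ be the orthogonal projection onto $\operatorname{span}(\partial_{t},J\partial_{t})$, and define the endomorphism
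\begin{equation}\label{eq-Pdelta}
P_{\delta}:=\tfrac12e_{\delta}^{-1}\,\delta\partial_{\delta}e_{\delta}=(\delta/\rho)^{4}(I-2\operatorname{pr}).
\end{equation}
By \cite[Proposition 2.1]{BK17},
\begin{equation}\label{eq-TT}
\tr P_{\delta}=0,\qquad\dv P_{\delta}=0,\qquad LP_{\delta}=0,\qquad\int_{X}|P_{\delta}|^{2}=\pi^{2}\delta^{4}.
\end{equation}
Since $t^{3}dt=\rho^{3}d\rho$, $|\nabla\rho|^{2}=1-(\delta/\rho)^{4}$ and $\delta\partial_{\delta}P_{\delta}=4(1-(\delta/\rho)^{4})P_{\delta}$, we also have
\begin{equation}\label{eq-EHcomp}
\int_{X}\langle\delta\partial_{\delta}P_{\delta},P_{\delta}\rangle=2\pi^{2}\delta^{4},\qquad\Delta\rho^{-3/2}\leq-\tfrac34\rho^{-7/2}.
\end{equation}

We recall two more facts from \cite[Section 1]{Bi13}; see also \cite[Section 2]{BK17}. First, the parallel self-dual forms identify a symmetric $2$-tensor on $X$ with a function and three anti-self-dual $2$-forms, and $-L$ becomes the Hodge Laplacian. In particular $-L\geq0$. Second, the $\mathcal{L}^{2}$-kernel of $L$ is the sum of $\R P_{\delta}$ and a plane on which the center of $U(2)$ acts by nontrivial rotations.

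The following Liouville theorem is in the spirit of \cite[Lemma A.1]{Wa13}.

\begin{lm}\label{lm-liouville}
Let $\vartheta\in[0,1]$. Let $h$ be a $\mathcal{C}^{2}$ symmetric $2$-tensor on $(X,e_{1})\times\R^{d}$ which is invariant under the center of $U(2)$ and satisfies $|h|\leq C\rho^{-3/2}$. For $y\in\R^{d}$, put $\Pi_{X}h(y)=\pi^{-2}\int_{X\times\{y\}}\langle h,P_{1}\rangle$. If
\[
\Delta h+2\vartheta\Rr h=\vartheta(\Pi_{X}h)P_{1},
\]
then $h=0$.
\end{lm}

\begin{proof}[Proof of Lemma \ref{lm-liouville}]
We have $|\Delta h|\leq C\rho^{-4}$, so interior estimates at scale $\rho$ give $|\nabla h|\leq C\rho^{-5/2}$. The $y$-derivatives of $h$ solve the same equation. By induction, every $y$-derivative $k$ of positive order satisfies $|k|+|\nabla k|\leq C\rho^{-5/2}$. Since $-L\geq0$, on each slice we have
\begin{align*}
\mathfrak{q}(k):={}&\int_{X}\left(|\nabla^{X}k|^{2}-2\vartheta\langle\Rr k,k\rangle\right)+\vartheta\pi^{2}(\Pi_{X}k)^{2}\\
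\geq{}&(1-\vartheta)\int_{X}|\nabla^{X}k|^{2}+\vartheta\pi^{2}(\Pi_{X}k)^{2}.
\end{align*}
By a cutoff argument, this holds whenever $|k|+\rho|\nabla^{X}k|=\BigO(\rho^{-3/2})$. Consequently, for $j\geq1$ the bounded functions $I_{j}(y)=\int_{X}|\nabla_{y}^{j}h|^{2}$ satisfy $\Delta I_{j}\geq2I_{j+1}$ on $\R^{d}$. The case $j=1$ shows that the average of $I_{2}$ over a ball of radius $R$ is $\BigO(R^{-2})$. Since $I_{2}$ is subharmonic, it vanishes. So $h$ is affine in $y$ and, being bounded, independent of $y$.

Integration by parts now gives $\mathfrak{q}(h)=0$. If $\vartheta<1$, then $h$ is parallel, hence zero. Suppose that $\vartheta=1$. Then $\Pi_{X}h=0$ and $Lh=0$. The trace of $h$ and its components involving $\R^{d}$ vanish, and its three anti-self-dual forms are closed. As a decaying solution of $Lh=0$, $h$ has an expansion $At^{-2}+\BigO(t^{-3})$ at infinity with $A$ constant, and closedness forces $A=0$. Thus $h\in\mathcal{L}^{2}$, and $h\in\R P_{1}$ by invariance. Since $\Pi_{X}h=0$, we conclude that $h=0$.
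\end{proof}

\section{Resolution of the Einstein orbifold}\label{sec-resolution}

Each circle in $\Gamma$ is a closed geodesic and a $T^{3}$-orbit. The identity component $T^{2}$ of its stabilizer acts effectively on the normal spaces and preserves $J$, so it acts as a maximal torus of $U(2)$. In particular, it contains the center of $U(2)$.

Take a Killing field from $T^{3}$ which has unit length on the circle. Its covariant derivative along the normal space commutes with $T^{2}$, so it lies in the Lie algebra of $T^{2}$. After subtracting a Killing field from $T^{2}$, we may assume that this derivative vanishes. Hence parallel transport along the circle is realized by elements of $T^{3}$.

We use Fermi coordinates $(\theta,x)$, $x\in\mathbb{C}^{2}$, associated with a parallel unitary normal frame. By the above, $G$-invariant tensors are independent of $\theta$, and $\iota(\theta,x)=(\theta,-x)$. We have $g_{Y}=d\theta^{2}+|dx|^{2}+q$, where $q=\BigO(|x|^{2})$ and
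\begin{equation}\label{eq-fermi}
q_{ij}=-\tfrac13R_{ikjl}x^{k}x^{l}+\BigO(|x|^{3}),\qquad q_{\theta\theta}=-R_{\theta k\theta l}x^{k}x^{l}+\BigO(|x|^{3}).
\end{equation}

Fix a small $t_{0}>0$. Extend $t=|x|$ from $\{|x|\leq3t_{0}\}$ to a smooth $G$-invariant function on $Y\setminus\Gamma$ which exceeds $3t_{0}$ elsewhere, and keep the notation $\rho=(t^{4}+\delta^{4})^{1/4}$. Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\delta\ll t_{0}$, define a $G$-invariant metric $\gamma=\gamma_{\delta}$ on $\N$ by
\begin{equation}
\gamma_{\delta}:=d\theta^{2}+|dx|^{2}+\chi(t/t_{0})\left(e_{\delta}-|dx|^{2}\right)+\left(1-\chi(t/\delta)\right)q
\end{equation}
on $\{t\leq3t_{0}\}$, and by $\gamma_{\delta}=g_{Y}$ elsewhere. On $\{t\leq\delta\}$ it equals $\hat\gamma:=d\theta^{2}+e_{\delta}$. Uniformly in $\delta$, it has bounded geometry at scale $\rho$, and $\vol\{\rho\leq R\}\leq CR^{4}$. Set
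\[
P:=\tfrac12\gamma^{-1}\,\delta\partial_{\delta}\gamma,\qquad\Pi_{\delta}T:=\frac{\int_{\N}\langle T,P\rangle\,d\!\vol_{\gamma}}{\int_{\N}|P|^{2}\,d\!\vol_{\gamma}}.
\]
We write $T=\BigO_{*}(\delta^{k}\rho^{l})$ if $|\nabla^{i}(\delta\partial_{\delta})^{j}T|_{\gamma}\leq C_{ij}\delta^{k}\rho^{l-i}$ for all $i,j\geq0$.

\begin{lm}\label{lm-cross}
On $\{t\leq t_{0}\}$, we have $\gamma-\hat\gamma=\BigO_{*}(\rho^{2})$ and $P-P_{\delta}=\BigO_{*}(\delta^{4}\rho^{-2})$. On $\{t\geq\delta\}$, we have $\gamma-g_{Y}=\BigO_{*}(\delta^{4}\rho^{-4})$. On all of $\N$,
\begin{gather*}
P,\ \ L_{\gamma}P,\ \ \Ric_{\gamma}-4\gamma\ =\ \BigO_{*}(\delta^{4}\rho^{-4}),\\
\tr P=\BigO_{*}(\delta^{4}\rho^{-2}),\qquad\dv P=\BigO_{*}(\delta^{4}\rho^{-3}),\qquad\Delta_{\gamma}\rho^{-3/2}\leq-\tfrac12\rho^{-7/2}+C.
\end{gather*}
\end{lm}

\begin{proof}[Proof of Lemma \ref{lm-cross}]
The first three estimates follow from the definition of $\gamma$, since $\delta\partial_{\delta}\chi(t/\delta)$ is supported where $\rho\asymp\delta$. Together with \eqref{eq-TT} and \eqref{eq-EHcomp}, they imply all the others except the one for $\Ric_{\gamma}-4\gamma$.

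That estimate follows by comparison with $\hat\gamma$ on $\{t\leq2\delta\}$ and with $g_{Y}$ on $\{t\geq t_{0}\}$. In between, write $\gamma=g_{\mathrm{flat}}+k+q$ with $k=e_{\delta}-|dx|^{2}=\BigO_{*}(\delta^{4}\rho^{-4})$. Both $g_{\mathrm{flat}}$ and $g_{\mathrm{flat}}+k$ are Ricci flat. Hence
\[
\Ric_{\gamma}-4g_{Y}=\int_{0}^{1}\!\!\int_{0}^{1}\partial_{c_{1}}\partial_{c_{2}}\Ric(g_{\mathrm{flat}}+c_{1}k+c_{2}q)\,dc_{1}dc_{2}=\BigO_{*}(\rho^{-2}\cdot\delta^{4}\rho^{-4}\cdot\rho^{2}).\qedhere
\]
\end{proof}

The next lemma is the analogue, along a circle, of Biquard's obstruction \cite{Bi13}.

\begin{lm}\label{lm-obstruction}
Let $|\Gamma|$ be the length of $\Gamma$. Then $\int_{\N}|P|^{2}=\pi^{2}|\Gamma|\delta^{4}(1+\BigO(\delta))$, and
\[
\Pi_{\delta}(\delta\partial_{\delta}P)=2+\BigO(\delta),\qquad\Pi_{\delta}(\Ric_{\gamma}-4\gamma)=-\mu+\BigO(\delta^{1/2}).
\]
The last two functions have bounded derivatives with respect to $\log\delta$.
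\end{lm}

\begin{proof}[Proof of Lemma \ref{lm-obstruction}]
Everything except the value of $\Pi_{\delta}(\Ric_{\gamma}-4\gamma)$ follows from \eqref{eq-TT}, \eqref{eq-EHcomp} and Lemma \ref{lm-cross}.

Put $R=\delta^{1/2}$. The region $\{t\geq R\}$ contributes $\BigO(\delta^{8}R^{-4})$ to $\int\langle\Ric_{\gamma}-4\gamma,P\rangle$. On $\{t\leq R\}$, let $k=\gamma-\hat\gamma$ and $\zeta=\dv_{\hat\gamma}k-\frac12d\tr_{\hat\gamma}k$. Then
\[
\Ric_{\gamma}=-\tfrac12L_{\hat\gamma}k+\sym\nabla\zeta+\BigO(\rho^{2}).
\]
We may drop the last term and the term $4\tr P$, and replace $(\gamma,P)$ by $(\hat\gamma,P_{\delta})$, at a total cost of $\BigO(\delta^{4}R^{2})$. Integrating by parts and using \eqref{eq-TT}, we obtain
\begin{equation}\label{eq-flux}
\begin{aligned}
\int_{\N}\langle\Ric_{\gamma}-4\gamma,P\rangle=\int_{\{t=R\}}\Big(&-\tfrac12\langle\nabla_{e}k,P_{\delta}\rangle+\tfrac12\langle k,\nabla_{e}P_{\delta}\rangle\\
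&+P_{\delta}(e,\zeta)\Big)+\BigO(\delta^{5}),
\end{aligned}
\end{equation}
where $e$ is the outward unit normal. Up to an error $\BigO(\delta^{9/2})$, we can evaluate the boundary integral with the flat metric, with $k$ replaced by the quadratic part of \eqref{eq-fermi}, and with $P_{\delta}$ replaced by $\delta^{4}t^{-4}(I-2\operatorname{pr})$.

Let $\Ric^{\perp}_{kl}=\sum_{i=1}^{4}R_{ikil}$, and let $\scal^{\perp}$ be its trace on the normal space. By homogeneity, the first two terms in the integrand of \eqref{eq-flux} add up to
\[
-3R^{-1}\langle k,P_{\delta}\rangle=\delta^{4}R^{-3}\left(\Ric^{\perp}(e,e)-2\sec(e,Je)\right).
\]
The Einstein condition gives $R_{\theta k\theta l}x^{k}x^{l}=4|x|^{2}-\Ric^{\perp}(x,x)$. Hence $\tr k=-4|x|^{2}+\frac23\Ric^{\perp}(x,x)$. The normal part of $\dv k$ is $\frac13\Ric^{\perp}x$, so the normal part of $\zeta$ is $4x-\frac13\Ric^{\perp}x$. The whole integrand is therefore
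\begin{equation}\label{eq-integrand}
\delta^{4}R^{-3}\left(\tfrac43\Ric^{\perp}(e,e)-2\sec(e,Je)-4\right).
\end{equation}

We now average over $e\in S^{3}$. Let $\omega=e_{1}\wedge e_{2}+e_{3}\wedge e_{4}$ as in \textbf{(E2)}. Then $e\wedge Je=\frac12(\omega+\omega_{e})$, where $\omega_{e}$ is uniformly distributed among the anti-self-dual bivectors of length $\sqrt2$. The curvature operator has trace $\frac14\scal^{\perp}$ on these bivectors. So $\sec(e,Je)$ has average $\frac14\Rm(\omega,\omega)+\frac1{24}\scal^{\perp}$, where
\[
\Rm(\omega,\omega)=R_{1212}+R_{3434}+2R_{1234}.
\]
Also, $\Ric^{\perp}(e,e)$ has average $\frac14\scal^{\perp}$. Condition \textbf{(E2)} says that
\begin{equation}\label{eq-isotropic}
\tfrac12\scal^{\perp}-\Rm(\omega,\omega)=-8\nu.
\end{equation}
Thus the bracket in \eqref{eq-integrand} has average
\[
\tfrac14\scal^{\perp}-\tfrac12\Rm(\omega,\omega)-4=-4\nu-4=-\mu.
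\]
Since $\{t=R\}$ has flat area $\pi^{2}|\Gamma|R^{3}$, the lemma follows.
\end{proof}

\section{Approximate solitons and the linearized operator}\label{sec-approx}

\subsection{Approximate solitons}
Let $\tau>0$ be a small parameter. By Lemma \ref{lm-warped}, $B$ has bounded geometry. For a tensor $u$ on $B$ and $y\in B$, define
\[
\hn{u}(y):=\sup_{U_{y}}|u|+\left(\tau bz^{1/2}\right)^{1/2}(y)\,[u]_{1/2,U_{y}},
\]
where $U_{y}$ is a normal coordinate ball of fixed radius about $y$, and $[\,\cdot\,]_{1/2}$ is the H\"older seminorm. Let $\mathcal{K}$ be the set of radial functions $v\in\mathcal{C}^{2,1/2}_{\mathrm{loc}}(B)$ with
\[
|v|\leq\tfrac12,\qquad|\nabla v|+\hn{\nabla^{2}v}\leq b^{-2}.
\]
For $v\in\mathcal{K}$, define functions on $B$ by
\[
\delta:=\tau\sqrt{z(1+v)},\qquad\eps:=b\delta,\qquad\ell:=\log\delta.
\]
In this section and in the fixed point argument, all constants are independent of $\tau$ and $v$. Lemma \ref{lm-radial} gives
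\begin{equation}\label{eq-delta}
\delta\asymp\tau b^{-1-\nu},\qquad\eps\asymp\tau b^{-\nu},\qquad\hn{\nabla\ell}+\hn{\nabla^{2}\ell}\leq Cb^{-2}.
\end{equation}
On $\M=B\times\N$, our approximate soliton is
\begin{equation}
\bar g:=g_{B}+b^{2}\gamma_{\delta},\qquad\bar f:=-F.
\end{equation}
Its Eguchi--Hanson bubbles have size $\eps$. We use the weights
\[
\sigma:=\min\{b\rho,1\},\qquad w:=\delta^{2}(\delta/\rho)^{3/2},\qquad\hat w:=(b\rho)^{-2}w=b^{-2}(\delta/\rho)^{7/2}.
\]
For small $\tau$ we have $\sigma\geq\eps$. Since $\delta\leq\rho\leq C$,
\begin{equation}\label{eq-weights}
\sigma^{-1}w\leq\eps b^{-2}(\delta/\rho)^{3/2},\qquad\sigma^{-2}w\leq b^{-2},\qquad\sigma^{-2}w^{2}\leq C\eps^{2}\hat w.
\end{equation}

Around each point of $\M$, take the product of normal charts of $B$ and of the fiber through that point, both of radius a small fixed multiple of $\sigma$, and dilate it to unit size. Let $|T|_{k,1/2}$ be the $\mathcal{C}^{k,1/2}$ norm of a tensor $T$ in this chart, multiplied by the power of $\sigma$ which makes its zeroth order part comparable to $|T|_{\bar g}$. Since $\sigma\leq\eps\rho/\delta$, a tensor $u$ pulled back from $B$ satisfies
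\begin{equation}\label{eq-pullback}
|u|_{0,1/2}\leq C(\rho/\delta)^{1/2}\hn{u}.
\end{equation}
Derivatives of $\ell$ enter those of $\bar g$ only with a factor $\BigO_{*}(\delta^{4}\rho^{-4})$. So in these charts $\sigma^{-2}\bar g$ is uniformly positive and bounded in $\mathcal{C}^{2,1/2}$. Also $d\bar f$ is bounded in $\mathcal{C}^{1,1/2}$, and the weights vary by bounded factors.

Let $\X$ and $\Y$ be the Banach spaces of $O(m+1)\times G$-invariant symmetric $2$-tensors with the norms
\[
\|h\|_{\X}:=\sup_{\M}w^{-1}|h|_{2,1/2},\qquad\|u\|_{\Y}:=\sup_{\M}\hat w^{-1}|u|_{0,1/2}.
\]
We use the same notation for invariant functions. To have fixed spaces, we define these norms with $v=0$. Any other $v\in\mathcal{K}$ gives uniformly equivalent norms.

\vskip0.2cm
Extend $P$ by zero on $TB$ and regard it as a symmetric $2$-tensor on $(\M,\bar g)$. For an invariant symmetric $2$-tensor $T$ on $\M$, define a radial function on $B$ by
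\[
\Pi T(y):=\Pi_{\delta(y)}\left(b^{-2}T|_{\{y\}\times\N}\right).
\]
Then $\Pi P=1$. The functional $\Pi_{\delta}$ is integration against a tensor density which, together with its $\delta\partial_{\delta}$-derivatives, is bounded by $C\rho^{-4}d\!\vol_{\gamma}$. Moreover $\int_{\N}\rho^{-4}(\delta/\rho)^{3/2}\leq C$ and $\sigma\geq\eps$. So if $c$ is a constant times a product of powers of $b$ and $\delta$, then
\begin{equation}\label{eq-Pi}
|T|_{0,1/2}\leq c\,(\delta/\rho)^{3/2}\quad\Longrightarrow\quad\hn{\Pi T}\leq Cc.
\end{equation}
The same implication holds with pointwise norms on both sides. Finally, put
\[
\mathcal{D}v:=\Delta_{0}v+2\langle\nabla\log z,\nabla v\rangle.
\]

\begin{lm}\label{lm-error}
For small $\tau$ and all $v\in\mathcal{K}$,
\begin{gather}
\|\bar E\|_{\Y}+\|\bar S\|_{\Y}\leq C,\qquad|{\Hess\bar f}|_{0,1/2}\leq Cb^{-2},\label{eq-error}\\
2\Rr_{\bar g}\leq V+C(b\rho)^{-2}(\delta/\rho)^{4},\label{eq-Rbound}\\
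2\Pi\bar E=-\frac{\mathcal{D}v}{1+v}+R_{1},\qquad\text{where }\hn{R_{1}}\leq C\eps^{1/2}b^{-2}.\label{eq-R1}
\end{gather}
\end{lm}

\begin{proof}[Proof of Lemma \ref{lm-error}]
The level sets $S^{m}\times\N$ of $s$ have shape operator $A=u_{1}I\oplus(u_{2}I+\ell'P)$. The Gauss, Codazzi and Riccati equations give the tangential, mixed and radial parts of $\bar E$ as
\[
\Ric_{S^{m}\times\N}-A'-(\tr A+F')A,\qquad\dv A-d\tr A,\qquad-\tr A'-|A|^{2}-F''.
\]
Also $\bar S=1-F''-(\tr A+F')F'$, and $\tr A+F'=H+\ell'\tr P$. Using \eqref{eq-ode}, we find
\begin{align*}
\bar E|_{T\N}={}&b^{-2}\gamma^{-1}(\Ric_{\gamma}-4\gamma)-(\Delta_{0}\ell)P-|\nabla\ell|^{2}\delta\partial_{\delta}P\\
&-(\tr P)\left(\langle\nabla\ell,\nabla\log b\rangle I+|\nabla\ell|^{2}P\right),\\
\bar E|_{TB\times T\N}={}&d\ell\otimes(\dv P-d\tr P),\\
\bar E|_{TB}={}&-(\tr P)\left(\nabla^{2}\ell+2\sym(d\ell\otimes d\log b)\right)\\
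&-\left(|P|^{2}+\delta\partial_{\delta}\tr P\right)d\ell\otimes d\ell,\\
\bar S={}&-(\tr P)\langle\nabla\ell,\nabla F\rangle,
\end{align*}
where the first expression is written as an endomorphism. By Lemma \ref{lm-cross}, \eqref{eq-delta} and \eqref{eq-pullback}, every term has $|\cdot|_{0,1/2}$ norm at most $Cb^{-2}(\delta/\rho)^{7/2}=C\hat w$. The tensor $\Hess\bar f$ is block diagonal, equal to $-\nabla^{2}F$ on $TB$ and to $-F'A$ on $T\N$. This proves \eqref{eq-error}.

On $\{t\geq\delta\}$, we have $|\nabla^{j}(\bar g-g_{0})|\leq C(b\rho)^{-j}(\delta/\rho)^{4}$ for $j\leq2$, so \eqref{eq-Rbound} follows from \eqref{eq-V}. On $\{t\leq\delta\}$, it follows from $|{\Rm_{\bar g}}|\leq C\eps^{-2}$.

Finally, we apply $\Pi$ to the formula for $\bar E|_{T\N}$ and use Lemma \ref{lm-obstruction}. The result is
\[
\Pi\bar E=-\mu b^{-2}-\Delta_{0}\ell-2|\nabla\ell|^{2}+\tfrac12R_{1},\qquad\hn{R_{1}}\leq C(\delta^{1/2}+\eps^{1/2})b^{-2}.
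\]
For the H\"older part of this bound, we use that the two functions in Lemma \ref{lm-obstruction} are uniformly Lipschitz on $B$. By the equation for $z$,
\[
2\Delta_{0}\ell+4|\nabla\ell|^{2}=\frac{\Delta_{0}\delta^{2}}{\delta^{2}}=-2\mu b^{-2}+\frac{\mathcal{D}v}{1+v}.
\]
Since $\delta\leq\eps$, this proves \eqref{eq-R1}.
\end{proof}

\subsection{The linearized operator}
The multiples of $P$ by slowly varying functions form an approximate kernel of $\mathcal{L}$. We remove it with a penalty term. For $\vartheta\in[0,1]$, let
\[
T_{\vartheta}h:=\Delta_{\bar f}h+\vartheta\left(2\Rr_{\bar g}h-\eps^{-2}(\Pi h)P\right).
\]
By \eqref{eq-pullback} and \eqref{eq-Pi},
\begin{equation}\label{eq-nonlocal}
\|\eps^{-2}(\Pi h)P\|_{\Y}\leq C\sup_{\M}w^{-1}|h|_{0,1/2}.
\end{equation}
Our charts have at most unit size, so $\Delta_{\bar f}$ does not map all of $\X$ into $\Y$. We therefore consider $T_{\vartheta}$ on the Banach space
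\[
\X_{v}:=\{h\in\X:\Delta_{\bar f}h\in\Y\},\qquad\|h\|_{\X_{v}}:=\|h\|_{\X}+\|\Delta_{\bar f}h\|_{\Y}.
\]
By Lemmas \ref{lm-warped} and \ref{lm-cross}, \eqref{eq-delta} and \eqref{eq-pullback}, we have $|{\Rm_{\bar g}}|_{0,1/2}\leq C(b\rho)^{-2}$. Together with \eqref{eq-nonlocal}, this shows that $T_{\vartheta}-T_{0}:\X\rightarrow\Y$ is uniformly bounded. Hence $T_{\vartheta}:\X_{v}\rightarrow\Y$ is bounded.

\begin{lm}\label{lm-inverse}
For small $\tau$, all $v\in\mathcal{K}$ and all $\vartheta\in[0,1]$, the operator $T_{\vartheta}:\X_{v}\rightarrow\Y$ is bijective, and
\begin{equation}\label{eq-apriori}
\|h\|_{\X}\leq C\|T_{\vartheta}h\|_{\Y}.
\end{equation}
The same holds for $\Delta_{\bar f}$ acting on functions.
\end{lm}

\begin{proof}[Proof of Lemma \ref{lm-inverse}]
\textit{Step 1: barriers.} Let $\beta_{0}=\frac74(1+\nu)$ and $\beta_{1}=\frac32(1+\nu)$. For $i=0,1$, define
\[
W_{i}:=\psi_{\beta_{i}}\left(\rho^{-3/2}+K\right).
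\]
On invariant functions, $\Delta_{\bar f}=\Delta_{0}+\ell'(\tr P)\partial_{s}+b^{-2}\Delta_{\gamma}$. Since $\partial_{s}\log\rho=\ell'(\delta/\rho)^{4}$, the terms of $\Delta_{\bar f}W_{i}$ which contain $\tr P$ or an $s$-derivative of $\rho$ are bounded by
\[
Cb^{-2}(\delta/\rho)^{4}W_{i}\leq C\delta^{2}(b\rho)^{-2}W_{i}.
\]
Lemmas \ref{lm-radial} and \ref{lm-cross} then give
\[
(\Delta_{\bar f}+V)W_{i}\leq b^{-2}\psi_{\beta_{i}}\left(-cK-\tfrac12\rho^{-7/2}+C\right)+C\delta^{2}(b\rho)^{-2}W_{i}.
\]
Choosing first $K$ large and then $\tau$ small, we obtain
\begin{equation}\label{eq-barrier}
(\Delta_{\bar f}+V)W_{i}\leq-c(b\rho)^{-2}W_{i}\quad\text{on }\M.
\end{equation}
By \eqref{eq-delta}, $\tau^{7/2}W_{0}\asymp w$, and $w/W_{1}\rightarrow0$ at infinity.

\vskip0.2cm
\textit{Step 2: the case $\vartheta=0$.} Given $u\in\Y$, solve $\Delta_{\bar f}h=u$ on $\{s\leq R\}$ with zero boundary values. The solution is unique, hence invariant. Kato's inequality, \eqref{eq-barrier} and $V\geq0$ give $|h|\leq C\|u\|_{\Y}w$. Letting $R\rightarrow\infty$ and using Schauder estimates together with $\sigma^{2}\hat w\leq w$, we obtain a solution with $\|h\|_{\X}\leq C\|u\|_{\Y}$. It is unique by the maximum principle, because $w\rightarrow0$ at infinity. The same argument applies to functions.

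\vskip0.2cm
\textit{Step 3: reduction to the bubbles.} Let $h\in\X_{v}$ and $u=T_{\vartheta}h$, and put $\|h\|_{0}=\sup|h|/w$. Schauder estimates, \eqref{eq-nonlocal} and interpolation give
\begin{equation}\label{eq-schauder}
\|h\|_{\X}\leq C\left(\|u\|_{\Y}+\|h\|_{0}\right).
\end{equation}
We have $|\eps^{-2}(\Pi h)P|\leq C\|h\|_{0}(\delta/\rho)^{1/2}\hat w$. Let $D>1$. By Kato's inequality and \eqref{eq-Rbound}, at points of $\{\rho>D\delta\}$ where $h\neq0$,
\begin{equation}\label{eq-kato}
(\Delta_{\bar f}+V)|h|\geq-C\left(\|u\|_{\Y}+D^{-1/2}\|h\|_{0}\right)\hat w.
\end{equation}
For $\eta>0$, set
\[
\Xi=\|u\|_{\Y}+D^{-1/2}\|h\|_{0}+\sup_{\{\rho\leq D\delta\}}\frac{|h|}{w},\qquad\Psi=C'\Xi\,\tau^{7/2}W_{0}+\eta W_{1}.
\]
If $C'$ is large, independently of $D$, then $|h|\leq\Psi$ on $\{\rho\leq D\delta\}$, and $(\Delta_{\bar f}+V)\Psi$ is strictly less than the right-hand side of \eqref{eq-kato}. The ratio $|h|/\Psi$ tends to zero at infinity. At a maximum with value $c_{0}>1$, we would have
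\[
(\Delta_{\bar f}+V)|h|\leq c_{0}(\Delta_{\bar f}+V)\Psi<(\Delta_{\bar f}+V)\Psi,
\]
contrary to \eqref{eq-kato}. Hence $|h|\leq\Psi$. Letting $\eta\rightarrow0$ and then fixing $D$ large, we get
\begin{equation}\label{eq-reduction}
\|h\|_{0}\leq C\Big(\|u\|_{\Y}+\sup_{\{\rho\leq D\delta\}}|h|/w\Big).
\end{equation}

\vskip0.2cm
\textit{Step 4: blow-up.} Suppose that \eqref{eq-apriori} fails. By \eqref{eq-schauder}, there are $\tau_{j}\rightarrow0$, $v_{j}$, $\vartheta_{j}\rightarrow\vartheta$ and $h_{j}$ such that
\[
\|h_{j}\|_{0}=1,\qquad\|h_{j}\|_{\X}\leq C,\qquad\|T_{\vartheta_{j}}h_{j}\|_{\Y}\rightarrow0.
\]
By \eqref{eq-reduction}, $|h_{j}|\geq cw$ at some point $p_{j}\in\{\rho\leq D\delta\}$. Let $\delta_{j},\eps_{j}$ be the values of $\delta,\eps$ at $p_{j}$. Both tend to zero. By \eqref{eq-delta} and Lemma \ref{lm-cross}, the pointed manifolds $(\M,\eps_{j}^{-2}\bar g,p_{j})$ subconverge to $(X,e_{1})\times\R^{m+2}$, and the rescaled drift tends to zero.

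The endomorphisms $\delta_{j}^{-2}\bar g^{-1}h_{j}$ subconverge in $\mathcal{C}^{2}_{\mathrm{loc}}$ to a nonzero $T^{2}$-invariant tensor $h$ with $|h|\leq C\rho^{-3/2}$. Since $G$ is transitive on $\Gamma$, dominated convergence and Lemma \ref{lm-obstruction} show that $\delta_{j}^{-2}\Pi h_{j}\rightarrow\Pi_{X}h$. So $h$ solves the equation in Lemma \ref{lm-liouville}, which is a contradiction. This proves \eqref{eq-apriori}.

Since $T_{\vartheta}-T_{0}$ is bounded from $\X$ to $\Y$, we also get $\|h\|_{\X_{v}}\leq C\|T_{\vartheta}h\|_{\Y}$. Bijectivity now follows from Step 2 and the method of continuity.
\end{proof}

The last lemma of this section will allow us to eliminate the penalty term.

\begin{lm}\label{lm-commute}
For $h\in\X$, the function $R_{2}(h):=\Pi(\mathcal{L}h)-\Delta_{g_{B}}\Pi h$ satisfies
\[
\hn{R_{2}(h)}\leq C\eps b^{-2}\|h\|_{\X}.
\]
\end{lm}

\begin{proof}[Proof of Lemma \ref{lm-commute}]
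Assume that $\|h\|_{\X}=1$. Regard $k=b^{-2}h|_{T\N}$ as a function from $B$ to the symmetric $2$-tensors on $\N$. In product coordinates, the Christoffel symbols of $\bar g$ consist of those of $g_{B}$, those of the fibers, and mixed ones. The mixed ones are given by the second fundamental form $d\log b\otimes I+d\ell\otimes P$ of the fibers, whose $|\cdot|_{1,1/2}$ norm is bounded. Therefore
\[
b^{-2}(\mathcal{L}h)|_{T\N}=\Delta_{g_{B}}k+b^{-2}L_{\gamma}k+b^{-2}T|_{T\N},
\]
where $T$ is linear in $(h,\nabla h)$ and $|T|_{0,1/2}\leq C\sigma^{-1}w$. We apply $\Pi_{\delta}$ to the three terms on the right.

By \eqref{eq-weights} and \eqref{eq-Pi}, $\hn{\Pi T}\leq C\eps b^{-2}$. In the second term we move $L_{\gamma}$ onto $P$. Since $L_{\gamma}P=\BigO_{*}(\delta^{4}\rho^{-4})$, the proof of \eqref{eq-Pi} gives
\[
\hn{\Pi_{\delta}L_{\gamma}k}\leq C\delta^{2}=C\eps^{2}b^{-2}.
\]
Finally, in $\Pi_{\delta}\Delta_{g_{B}}k-\Delta_{g_{B}}\Pi_{\delta}k$ the second derivatives of $k$ cancel. What remains are integrals of $k$ and of its first derivatives along $B$ against $\delta\partial_{\delta}$-derivatives of the density of $\Pi_{\delta}$, multiplied by derivatives of $\ell$ of order at most two. By \eqref{eq-delta}, these obey the same bound as $\Pi T$.
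\end{proof}

\section{Proof of Theorem \ref{thm-gluing}}\label{sec-gluing}

\begin{proof}[Proof of Theorem \ref{thm-gluing}]
\textit{Step 1: the fixed point map.} For a constant $\Lambda\geq1$ to be chosen, let
\[
\mathcal{B}:=\left\{(v,h,\varphi):v\in\mathcal{K},\ \|h\|_{\X}+\|\varphi\|_{\X}\leq\Lambda\right\}.
\]
This set is convex and compact in the $\mathcal{C}^{2}_{\mathrm{loc}}$ topology. Let $(v,h,\varphi)\in\mathcal{B}$, with $\tau$ small in terms of $\Lambda$. In our charts, the rescaled expressions $\mathcal{E}$ and $\mathcal{S}$ are smooth functions of the $2$-jets of $\bar g,h,\varphi$ and the $1$-jet of $d\bar f$. Taylor's theorem, \eqref{eq-error} and \eqref{eq-weights} give
\begin{equation}\label{eq-Q}
|Q_{1}|_{0,1/2}+|Q_{2}|_{0,1/2}\leq C\Lambda^{2}\sigma^{-2}w^{2}\leq C\Lambda^{2}\eps^{2}\hat w.
\end{equation}
We define $(v^{+},h^{+},\varphi^{+})$ by
\begin{align}
T_{1}h^{+}&=2\bar E+2Q_{1}(h,\varphi),\label{eq-fp1}\\
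\Delta_{\bar f}\varphi^{+}&=\langle h^{+},\Hess\bar f\rangle-\bar S-Q_{2}(h,\varphi),\label{eq-fp2}\\
\mathcal{D}v^{+}&=\Theta:=(1+v)\left(R_{1}+2\Pi Q_{1}(h,\varphi)-R_{2}(h)\right),\label{eq-fp3}
\end{align}
where the background is the one determined by $v$. The first two equations are solved by Lemma \ref{lm-inverse}. By \eqref{eq-error} and \eqref{eq-Q},
\[
\|h^{+}\|_{\X}+\|\varphi^{+}\|_{\X}\leq C_{1}(1+\Lambda^{2}\tau^{2}),
\]
with $C_{1}\geq1$ independent of $\Lambda$. We fix $\Lambda=2C_{1}$.

For \eqref{eq-fp3}, we take the solution with
\[
(v^{+})'=\frac{1}{z^{2}\mathcal{A}}\int_{0}^{s}z^{2}\mathcal{A}\,\Theta,\qquad\lim_{s\rightarrow\infty}v^{+}=0.
\]
By \eqref{eq-R1}, \eqref{eq-Pi}, \eqref{eq-Q} and Lemma \ref{lm-commute},
\[
\hn{\Theta}\leq C\eps^{1/2}b^{-2}\leq C\tau^{1/2}b^{-2-\nu/2}.
\]
Hence $(*)$ gives $|(v^{+})'|\leq C\tau^{1/2}\min\{s,1\}b^{-2-\nu/2}$. This is integrable in $s$, so $v^{+}$ is well defined and $|v^{+}|\leq C\tau^{1/2}$. The equation then bounds $|\nabla^{2}v^{+}|$, and Schauder estimates on balls of fixed size in $B$ yield
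\[
|\nabla v^{+}|+\hn{\nabla^{2}v^{+}}\leq C\tau^{1/2}b^{-2-\nu/2}.
\]
So for small $\tau$ we have defined a map from $\mathcal{B}$ to itself.

This map is continuous. Indeed, suppose that a sequence in $\mathcal{B}$ converges in $\mathcal{C}^{2}_{\mathrm{loc}}$. Since $\N$ is compact, the coefficients and data in \eqref{eq-fp1}--\eqref{eq-fp3} converge locally uniformly. Every subsequential limit of the images solves the limit equations and obeys the bounds above. By uniqueness, it is the image of the limit. The Schauder--Tychonoff theorem now provides a fixed point $(v,h,\varphi)\in\mathcal{B}$.

\vskip0.2cm
\textit{Step 2: the fixed point is a soliton.} Apply $\Pi$ to \eqref{eq-fp1}. Using $\Pi P=1$, \eqref{eq-R1} and \eqref{eq-fp3}, we obtain
\[
\Delta_{g_{B}}\Pi h+R_{2}(h)-\eps^{-2}\Pi h=-\frac{\mathcal{D}v}{1+v}+R_{1}+2\Pi Q_{1}=R_{2}(h).
\]
Thus $\Delta_{g_{B}}\Pi h=\eps^{-2}\Pi h$. Since $|\Pi h|\leq C\delta^{2}\rightarrow0$ at infinity, the maximum principle gives $\Pi h=0$. By \eqref{eq-expansion}, equations \eqref{eq-fp1} and \eqref{eq-fp2} now say that $\mathcal{E}=\mathcal{S}=0$. Also $|\xi|\leq C\sigma^{-1}w\leq C\eps b^{-2}\rightarrow0$ at infinity. By Lemma \ref{lm-gauge},
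\[
g=\bar g+h,\qquad f=-F+\varphi
\]
is a smooth gradient steady Ricci soliton with $\scal+|\nabla f|^{2}=1$.

\vskip0.2cm
\textit{Step 3: curvature.} The quantity $|h|+|\varphi|\leq C\delta^{2}$ is small and tends to zero at infinity. So $g$ is complete and $f$ is proper, and $f$ is negative after subtracting a constant. The level sets of $s$ have diameter $\BigO(\sqrt s)$, hence $r/s\rightarrow1$ and $b^{2}\asymp1+r$. By \eqref{eq-error} and \eqref{eq-weights},
\begin{gather*}
|{\Ric_{g}}|=|{\Hess_{g}f}|\leq C|{\Hess\bar f}|+C\sigma^{-2}w\leq Cb^{-2},\\
\scal_{g}=1-|\nabla f|^{2}=1-(F')^{2}+\BigO(\sigma^{-1}w)=\scal_{g_{0}}+\BigO(\eps b^{-2}).
\end{gather*}
By Lemma \ref{lm-warped}, this proves (1) and shows that $\scal_{g}\asymp b^{-2}$ for small $\tau$. In particular, \textbf{(A0)} holds.

Next, $|{\Rm_{g}-\Rm_{\bar g}}|\leq C\sigma^{-2}w\leq Cb^{-2}$, and $|{\Rm_{\bar g}}|\leq C\sigma^{-2}\leq C\eps^{-2}$. Near the exceptional set $\{t=0\}$, each fiber is locally the product of a line and an Eguchi--Hanson metric of size $\eps$. The fibers have bounded second fundamental form, so the Gauss equation gives $|{\Rm_{\bar g}}|\geq c\eps^{-2}-C$ on $\{t=0\}$. This set contains a curve going to infinity, so it meets every large distance sphere. Since $\eps^{-2}\asymp\tau^{-2}(1+r)^{\nu}$, we obtain (3).

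\vskip0.2cm
\textit{Step 4: noncollapsing.} The Eguchi--Hanson metric is Ricci flat with asymptotic volume ratio $\frac12$. By the Bishop--Gromov theorem, each of its balls has at least half the Euclidean volume. The metric $\gamma_{\delta}$ is uniformly equivalent to $\hat\gamma$ on $\{t\leq3t_{0}\}$ and to $g_{Y}$ on $\{t\geq t_{0}\}$. Hence, for each fixed $A_{0}$, balls of radius $R\leq A_{0}$ in $(\N,\gamma_{\delta})$ have volume at least $cR^{5}$, uniformly in $\delta$.

By Lemma \ref{lm-warped} and \eqref{eq-delta}, a ball in $B$ with center $y$ and radius $R\leq A_{0}b(y)$ has volume at least $cR^{m+1}$, and $b$ and $\delta$ vary by bounded factors on it. Over such a ball, $g$ is therefore uniformly equivalent to the product metric $g_{B}+b(y)^{2}\gamma_{\delta(y)}$. It follows that
\begin{equation}\label{eq-volume}
\vol B_{g}(x,R)\geq c(A_{0})R^{n}\qquad\text{for all }x\in\M\text{ and }R\leq A_{0}b(x).
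\end{equation}
Since $\scal_{g}\asymp b^{-2}$, the condition $\scal_{g}(x)\leq R^{-2}$ implies $R\leq A_{0}b(x)$ for a fixed $A_{0}$. This proves (2).
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

It remains to find admissible manifolds with large $\nu$. In this section, the letters $a,y,\theta,\phi,\beta,\psi$ have their customary meaning for $Y^{p,q}$. We use the following facts from \cite{GMSW04,MS06}. For coprime integers $0<q<p$, there is a Sasaki--Einstein metric with $\Ric=4g_{Y}$ on $Y^{p,q}\cong S^{2}\times S^{3}$, given locally by
\begin{gather*}
g_{Y}=g_{T}+\tfrac19\left(d\psi-\cos\theta\,d\phi+y(d\beta+\cos\theta\,d\phi)\right)^{2},\\
g_{T}=\frac{1-y}{6}\left(d\theta^{2}+\sin^{2}\theta\,d\phi^{2}\right)+\frac{dy^{2}}{U}+\frac{U}{36}(d\beta+\cos\theta\,d\phi)^{2},\\
U(y)=\frac{2(a-3y^{2}+2y^{3})}{1-y}.
\end{gather*}
The transverse metric $g_{T}$ is K\"ahler--Einstein with $\Ric=6g_{T}$. The constant $a$ lies in $(0,1)$, and $y$ ranges between the zeros $y_{1}<0<y_{2}<1$ of $U$, where
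\[
y_{2}=\frac{2p+3q-\sqrt{4p^{2}-3q^{2}}}{4p}.
\]
The group $SU(2)\times U(1)^{2}$ acts by automorphisms of the Sasaki structure which preserve $y$. The Reeb field lies in the Lie algebra of its maximal torus $T^{3}$. As a $T^{3}$-manifold, $Y^{p,q}$ is the quotient of $S^{3}\times S^{3}\subset\mathbb{C}^{2}\times\mathbb{C}^{2}$ by the circle action
\begin{equation}\label{eq-circle}
\zeta\cdot(z_{1},z_{2},z_{3},z_{4})=(\zeta^{p}z_{1},\zeta^{p}z_{2},\zeta^{k}z_{3},\zeta^{l}z_{4}),\qquad\{k,l\}=\{-p\pm q\}.
\end{equation}
We order $z_{3},z_{4}$ so that $\{z_{4}=0\}=\{y=y_{2}\}$. The sets $\{z_{1}=0\}$ and $\{z_{2}=0\}$ are the sets $\{\theta=0\}$ and $\{\theta=\pi\}$.

\begin{lm}\label{lm-Ypq}
If $p$ and $q$ are odd, then $Y^{p,q}$ is $\nu$-admissible with
\[
\nu=\frac{1+5y_{2}}{2(1-y_{2})}.
\]
\end{lm}

\begin{proof}[Proof of Lemma \ref{lm-Ypq}]
Let $\iota=\operatorname{diag}(1,-1,1,-1)\in T^{3}$. Suppose that $\iota$ agrees with the action \eqref{eq-circle} of some $\zeta$ at a point of $S^{3}\times S^{3}$. Then $z_{1}z_{2}=0$ and $\zeta^{2p}=1$. Since $l$ is even, $(\zeta^{l})^{p}=1$. Since $p$ is odd, this excludes $\zeta^{l}=-1$, so $z_{4}=0$. Conversely, taking $\zeta=\pm1$ shows that all points with $z_{1}z_{2}=z_{4}=0$ are fixed. Thus $\Gamma$ consists of the two circles $\{y=y_{2},\ \theta\in\{0,\pi\}\}$.

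Let $G$ be generated by $T^{3}$ and the Weyl element $j\in SU(2)$, which normalizes $T^{3}$ and exchanges the two circles. The isometries $j\iota j^{-1}$ and $\iota$ both fix $\Gamma$ and act by $-1$ on its normal bundle, so they coincide. Hence $\iota$ is central in $G$, and \textbf{(E1)} holds.

\vskip0.2cm
We next compute the curvature. On a Sasaki manifold, the curvature components involving the Reeb field, and the O'Neill tensor of the Reeb foliation, are the same as for the Hopf fibration $S^{5}\rightarrow\mathbb{CP}^{2}$. The curvature tensor of $g_{T}$ differs from that of $\mathbb{CP}^{2}$ only by its anti-self-dual Weyl tensor $W^{-}$. Therefore
\[
\Rm_{g_{Y}}=\Rm_{S^{5}}+W^{-},
\]
where $W^{-}$ is a tensor on the horizontal space.

Write the K\"ahler form of $g_{T}$ as $\omega_{1}+\omega_{2}$, where $\omega_{2}$ is the area form of the $(y,\beta)$-surfaces. Each such surface is fixed by a circle of local isometries of $g_{T}$ which rotates its normal planes. So the surface is totally geodesic, and $\omega_{1}-\omega_{2}$ is an eigenform of $W^{-}$. If its eigenvalue is $2\lambda$, then the other two eigenvalues both equal $-\lambda$. The Gauss curvature of the surface is then $4+\lambda$, and it also equals $-U''/2$. Since
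\[
U=6(1-y)-4(1-y)^{2}-\frac{2(1-a)}{1-y}
\]
and $U(y_{2})=0$, we obtain
\[
0<\lambda=\frac{2(1-a)}{(1-y)^{3}}\leq\lambda(y_{2})=\frac{6}{1-y_{2}}-4=1+2\nu.
\]

The circles in $\Gamma$ are Reeb orbits, so their normal spaces are horizontal. Let $J$ be the transverse complex structure on the plane tangent to $\{y=y_{2}\}$, and its negative on the orthogonal plane. Then $J$ is $G$-invariant, and its K\"ahler form is $\omega=\omega_{1}-\omega_{2}$. Along $\Gamma$ we have $\scal^{\perp}=12$ and $\Rm(\omega,\omega)=2+4\lambda(y_{2})$. Hence
\[
\tfrac12\scal^{\perp}-\Rm(\omega,\omega)=4-4\lambda(y_{2})=-8\nu.
\]
This is \textbf{(E2)}, in the form \eqref{eq-isotropic}.

Finally, $W^{-}$ acts on the trace-free horizontal symmetric tensors $\Lambda^{+}\otimes\Lambda^{-}$ with eigenvalues $2\lambda$ and $-\lambda$, and it acts by zero on their orthogonal complement. So the eigenvalues of $\Rr_{g_{Y}}$ are $4$, $-1$, $2\lambda-1$ and $-\lambda-1$. All of them are at most $4+4\nu$, which is \textbf{(E3)}.
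\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $p$ odd and $q=p-2$, so that $p$ and $q$ are coprime. As $p\rightarrow\infty$, we have $y_{2}\rightarrow1$, and the number $\nu$ in Lemma \ref{lm-Ypq} tends to infinity. Choose $p$ so that $\nu>N$, and apply Theorem \ref{thm-gluing} with $m=n-6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cl-sharp}]
Statement (1) holds because $\nu$ is arbitrarily large for fixed $n$ in Theorem \ref{thm-main}. For (2), take $h(r)=r^{-1}$. Statement (3) follows from Theorem \ref{thm-main} and \eqref{eq-volume} with $R=1$.
\end{proof}

\end{document}
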